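# The diamond ideal at the successor of a singular cardinal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\lambda$ be a singular strong limit cardinal, with GCH at $\lambda$ and $\lambda^+$. We determine on which families of subsets of $\lambda^+$ diamond can be made to fail without adding $\lambda$-sequences. A normal ideal on the ordinals of cofinality $\mathrm{cf}(\lambda)$ generates the ideal of non-diamond sets of such an extension if and only if each of its members has a fat complement. The extension can be chosen to preserve the stationary sets of this cofinality, and so that each of its stationary sets either carries diamond or has uniformization for one fixed ladder system. This gives the exact scope of the uniformization method of [Sh:667], where a single non-reflecting set is treated. We also show that GCH and full stationary reflection at $\aleph_{\omega+1}$ are consistent with weak diamond failing densely in cofinality $\omega$.

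## Annotated Content

**§1 A set without diamond has a fat complement**

[We prove in ZFC two restrictions on the ideal of non-diamond sets, for any singular $\lambda$ with $2^\lambda=\lambda^+$: it is normal, and its members have fat complements.]

**§2 Iterating over a family of stationary sets**

[For $\lambda$ strong limit we study iterations with supports of size $\le\lambda$ in which each step has its own stationary set. These sets may reflect. We only ask that their diagonal unions have fat complements.]

**§3 Every normal ideal with fat complements is a diamond ideal**

[The main result, Theorem 3.1, says that the restrictions of §1 are the only ones. In particular, diamond on a set of the critical cofinality can be destroyed exactly when the stationarity of that set can.]

**§4 Weak diamond can fail densely while all stationary sets reflect**

[A $\lambda^+$-directed closed forcing makes weak diamond fail on a stationary part of every stationary set of the critical cofinality. We apply it at $\aleph_{\omega+1}$.]

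## §1 A set without diamond has a fat complement

Throughout, $\lambda$ is singular, $\sigma=\mathrm{cf}(\lambda)$, $\kappa=\lambda^+$ and $S^\kappa_\sigma=\{\delta<\kappa:\mathrm{cf}(\delta)=\sigma\}$. Fix an increasing sequence $\langle\lambda_i:i<\sigma\rangle$ of infinite cardinals with limit $\lambda$. For $\alpha<\kappa$ fix a decomposition $\alpha=\bigcup_{i<\sigma}a_{\alpha,i}$ with $|a_{\alpha,i}|\le\lambda_i$. A forcing is *$\lambda$-distributive* if it adds no $\lambda$-sequences of ordinals. We write $q\ge p$ when $q$ is stronger than $p$.

If $2^\lambda=\kappa$, then diamond holds on every stationary set disjoint from $S^\kappa_\sigma$ [Sh:922], so only subsets of $S^\kappa_\sigma$ are at issue. For these, diamond was obtained from reflection together with weak square in [Sh:186] and [Ze], and from reflection together with the weaker principle SAP in [R1]. Our condition is the one that Krueger [Kr] showed to imply non-saturation. The proof of 1.3 uses the technique of dropping into decreasing clubs from Shelah's club guessing theorems; compare [GS].

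**1.1 Definition.**

1) $F\subseteq\kappa$ is *fat* if for every club $E\subseteq\kappa$ and every regular uncountable $\theta<\lambda$, the set $F\cap E$ contains a closed set of order type $\theta+1$ (see [AS]).

2) The *weak diamond* $\Phi_S$ says that for every $F:{}^{<\kappa}\lambda\to2$ there is $h:S\to2$ such that $\{\delta\in S:F(g\restriction\delta)=h(\delta)\}$ is stationary for every $g:\kappa\to\lambda$. By coding, this is equivalent to the form in [DS], where $g$ has two values.

3) A *normal ideal on $S^\kappa_\sigma$* is a family of subsets of $S^\kappa_\sigma$ that contains the non-stationary ones and is closed under subsets and diagonal unions $\nabla_{\nu<\kappa}S_\nu=\{\delta:(\exists\nu<\delta)\ \delta\in S_\nu\}$. The *diamond ideal* is $\{S\subseteq S^\kappa_\sigma:\neg\diamondsuit_S\}$.

4) A *ladder* in $\delta\in S^\kappa_\sigma$ is an increasing $\sigma$-sequence with limit $\delta$. A ladder system $\langle L_\delta:\delta\in S^\kappa_\sigma\rangle$ has *uniformization on $S$* if the following holds. For every $\langle c_\delta:\delta\in S\rangle$ with $c_\delta\in\prod_{i<\sigma}\lambda_i$ there are $g:\kappa\to\lambda$ and a club $E$ such that, for each $\delta\in S\cap E$, $g(L_\delta(i))=c_\delta(i)$ for all large $i<\sigma$.

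Recall that $\diamondsuit_S$ implies $\Phi_S$. Uniformization on $S$ refutes $\Phi_S$: for $x\in{}^\delta\lambda$ let $F(x)=1$ iff $x\circ L_\delta$ is eventually $1$, and given $h$, uniformize the constant functions $1-h(\delta)$.

The next fact is well known.

**1.2 Fact.** The diamond ideal is normal.

*Proof.* Suppose $\diamondsuit_{S_\nu}$ fails for each $\nu<\kappa$, and let $A_\delta\subseteq\delta\times\delta$ for $\delta<\kappa$. Choose $X_\nu\subseteq\kappa$ and a club $E_\nu$ such that $X_\nu\cap\delta\ne\{\beta:(\nu,\beta)\in A_\delta\}$ for all $\delta\in S_\nu\cap E_\nu$. Then $\bigcup_\nu\{\nu\}\times X_\nu$ is not guessed at any point of $\nabla_\nu S_\nu$ that lies in the diagonal intersection of the $E_\nu$. $\square_{1.2}$

**1.3 Claim.** Let $\theta<\lambda$ be regular. Then there is $\langle N_\delta:\delta<\kappa\rangle$ with $N_\delta\subseteq\delta+1$ and $|N_\delta|\le\theta^+$ such that

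$(*)$ every club of $\kappa$ contains a closed set $c$ of order type $\theta+1$ with $c\cap\delta\subseteq N_\delta$ for all $\delta\in c$.

*Proof.* For limit $\beta<\kappa$ fix a cofinal $C_\beta\subseteq\beta$ of order type $\mathrm{cf}(\beta)$. For a club $E$, let $N^E_\delta$ be the smallest set $N$ containing $\delta$ with this closure property: if $\beta\in N$ is a limit ordinal of cofinality $\le\theta^+$ and $\alpha\in C_\beta\setminus\min(E)$, then $\max(E\cap(\alpha+1))\in N$. Then $|N^E_\delta|\le\theta^+$, and $\beta\in N^E_\delta$ implies $N^E_\beta\subseteq N^E_\delta$.

Suppose that $\langle N^E_\delta:\delta<\kappa\rangle$ fails $(*)$ for every $E$. Choose decreasing clubs $E_\varepsilon$ for $\varepsilon<\theta^+$ such that $E_{\varepsilon+1}$ consists of limit points of $E_\varepsilon$ and witnesses the failure for $E_\varepsilon$. Let $c=\{\gamma_j:j\le\theta\}$ list the first $\theta+1$ members of $E=\bigcap_\varepsilon E_\varepsilon$.

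For $0<j\le\theta$, the ordinal $\gamma_j$ is a limit of cofinality $\le\theta^+$. This is clear for limit $j$. For successor $j$, each $E_\varepsilon\cap\gamma_j$ is club in $\gamma_j$, so $\mathrm{cf}(\gamma_j)>\theta^+$ would make $E\cap\gamma_j$ unbounded in $\gamma_j$.

We show by induction on $j\le\theta$ that if $i<j$, then $\gamma_i\in N^{E_\varepsilon}_{\gamma_j}$ for all large $\varepsilon$. Pick $\alpha\in C_{\gamma_j}\setminus\gamma_i$. The ordinals $\max(E_\varepsilon\cap(\alpha+1))$ do not increase with $\varepsilon$, so they are eventually constant. Their final value lies in $E$, hence it is $\gamma_k$ for some $k\in[i,j)$. For large $\varepsilon$ we therefore have $N^{E_\varepsilon}_{\gamma_k}\subseteq N^{E_\varepsilon}_{\gamma_j}$. Either $k=i$ or the induction hypothesis applies to $k$.

There are only $\theta$ pairs $i<j$, so one $\varepsilon<\theta^+$ serves all of them. Since $c\subseteq E_{\varepsilon+1}$, this contradicts the choice of $E_{\varepsilon+1}$. $\square_{1.3}$

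**1.4 Theorem.** Assume

(a) $2^\lambda=\kappa$,

(b) $S\subseteq S^\kappa_\sigma$ and $\kappa\setminus S$ is not fat.

Then $\diamondsuit_S$ holds.

*Proof.* By a theorem of Rinot ([R1]; see also [R2, §1]), under (a) it suffices to find families $\mathcal A_\delta\subseteq[\delta]^{<\lambda}$ of size $\le\lambda$ with the following property. For every unbounded $Z\subseteq\kappa$ there are stationarily many $\delta\in S$ such that $\sup(A\cap Z)=\delta$ for some $A\in\mathcal A_\delta$.

By (b) there are a club $E^*$ and a regular $\theta<\lambda$ such that every closed subset of $E^*$ of order type $\theta+1$ meets $S$. We may assume $\theta>\sigma$. Take $\langle N_\delta\rangle$ from 1.3, and put
$$A_{\delta,i}=\bigcup\{a_{\beta,i}:\beta\in N_\delta\},\qquad\mathcal A_\delta=\{A_{\delta,i}:i<\sigma\}.$$

Let $Z$ be unbounded and $E$ a club. By $(*)$ find $c=\{\gamma_j:j\le\theta\}\subseteq E\cap E^*$ consisting of limit points of $Z$. Pick $z_j\in Z\cap(\gamma_j,\gamma_{j+1})$ for $j<\theta$. For some $i<\sigma$ the set $J=\{j:z_j\in a_{\gamma_{j+1},i}\}$ is unbounded in $\theta$. The set $\{\gamma_j:0<j=\sup(J\cap j)\}$ is closed of order type $\theta+1$, so it contains some $\delta\in S$. As $c\cap\delta\subseteq N_\delta$, we have $\sup(A_{\delta,i}\cap Z)=\delta$. $\square_{1.4}$

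**1.5 Remark.** Clause (b) holds for $S=S^\kappa_\sigma$, the case raised by Shelah (Question 1 of [R2]). Below, 1.4 gives the necessity of our condition, and it is also used in the proof of sufficiency (2.12).

## §2 Iterating over a family of stationary sets

In [Sh:186] and [Sh:667, §2], uniformization is forced on one non-reflecting subset of $S^\kappa_\sigma$. Gitik and Rinot [GR] destroy diamond on one generically added set, which may reflect. Fat complements appear in the inaccessible case in [Sh:587]. The trees of conditions used here come from these papers of Shelah. We prove what we need about them, because our stationary set varies along the iteration and may reflect.

**2.1 Hypothesis.** $\lambda$ is a strong limit and $2^\lambda=\kappa$.

Models below are elementary submodels of $(H(\chi),\in,<^*)$ for a large regular $\chi$. They have size $\lambda$, include $\lambda+1$, and contain the objects fixed in §1.

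**2.2 Definition.** 1) An *iteration* of length $\alpha^*\le\kappa^+$ consists of forcings $\mathbb P_\alpha$ for $\alpha\le\alpha^*$, and of sets $S_\xi$ and names $\langle\dot B^\xi_\delta:\delta\in S_\xi\rangle$ for $\xi<\alpha^*$, such that:

(a) $S_\xi\subseteq S^\kappa_\sigma$, and $\dot B^\xi_\delta$ is a $\mathbb P_\xi$-name for a subset of $({}^\delta\lambda)^V$.

(b) $p\in\mathbb P_\alpha$ iff $p$ is a function from a subset of $\alpha$ of size $\le\lambda$ into ${}^{<\kappa}\lambda$, $p\restriction\xi\in\mathbb P_\xi$ for all $\xi<\alpha$, and
$$p\restriction\xi\Vdash p(\xi)\restriction\delta\in\dot B^\xi_\delta$$
whenever $\xi\in\mathrm{dom}(p)$, $\delta\in S_\xi$, $\delta\le\mathrm{lg}(p(\xi))$ and $p(\xi)\restriction\delta$ is not eventually $0$.

(c) $q\ge p$ iff $\mathrm{dom}(q)\supseteq\mathrm{dom}(p)$ and $q(\xi)\supseteq p(\xi)$ for all $\xi\in\mathrm{dom}(p)$.

2) For $0<\alpha\le\alpha^*$ with $\alpha<\kappa^+$, fix $e_\alpha$ mapping $\kappa$ onto $\alpha$, and let $S^*_\alpha=\nabla_{\nu<\kappa}S_{e_\alpha(\nu)}$. Modulo a non-stationary set, this does not depend on $e_\alpha$. The iteration is *admissible* if every $\kappa\setminus S^*_\alpha$ is fat.

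3) The *entries* of $p$ are the sequences $p(\xi)$. To *pad $p$ to $\gamma$* is to extend by zeros, up to length $\gamma$, each entry shorter than $\gamma$. Unions of conditions are taken entry by entry.

If $S_\xi=\emptyset$, step $\xi$ just adds a Cohen function from $\kappa$ to $\lambda$.

**2.3 Fact.** For any iteration:

1) If $p\in\mathbb P_\alpha$, $\xi\le\alpha$ and $p\restriction\xi\le q\in\mathbb P_\xi$, then $q\cup p\restriction[\xi,\alpha)\in\mathbb P_\alpha$. So $\mathbb P_\xi$ is a complete subforcing of $\mathbb P_\alpha$.

2) A condition remains a condition if we add $\le\lambda$ empty entries, extend entries by zeros, or append one arbitrary value to some entries.

3) Let $D\subseteq\mathbb P_\alpha$ be directed of size $\le\lambda$, with union $p$. Suppose that for each $\xi\in\mathrm{dom}(p)$, either $\mathrm{lg}(p(\xi))\notin S_\xi$ or $p(\xi)=r(\xi)$ for some $r\in D$. Then $p\in\mathbb P_\alpha$.

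4) $|\mathbb P_\alpha|\le\kappa$ for $\alpha<\kappa^+$, and $\mathbb P_{\kappa^+}$ is $\kappa^+$-c.c. of size $\kappa^+$.

5) The generic function $g_\xi:\kappa\to\lambda$ added at step $\xi$ satisfies $g_\xi\restriction\delta\in B^\xi_\delta$ for all $\delta\in S_\xi$ in some club.

*Proof.* Parts (1)–(3) follow by induction on the coordinates. In (2), every new initial segment of limit length is eventually $0$. In (3), the only demand on $p(\xi)$ not inherited from members of $D$ concerns $\delta=\mathrm{lg}(p(\xi))$.

For (4), use $\kappa^\lambda=\kappa$ and the $\Delta$-system lemma. Two conditions that agree on their common domain have their union as an upper bound. For (5), the set $\{\nu:g_\xi(\nu)\neq0\}$ is unbounded by (2); take its limit points. $\square_{2.3}$

**2.4 Claim.** Assume $F\subseteq\kappa$ is fat, $\theta<\lambda$ is regular and $y\in H(\chi)$. Then there is an increasing continuous chain of models $\langle N_\varepsilon:\varepsilon\le\theta\rangle$ such that

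(a) $y\in N_0$ and $\langle N_\zeta:\zeta\le\varepsilon\rangle\in N_{\varepsilon+1}$ for $\varepsilon<\theta$,

(b) $N_\varepsilon\cap\kappa\in F$ for every limit $\varepsilon\le\theta$.

*Proof.* This is the approachability argument of [Sh:108], run inside a closed subset of $F$. By increasing $\theta$ and later restricting the chain, we may assume $\theta\ge\sigma$.

Let $\langle M_\gamma:\gamma<\kappa\rangle$ be a continuous chain of models with $y\in M_0$ and $\langle M_\beta:\beta\le\gamma\rangle\in M_{\gamma+1}$. Choose a closed $c\subseteq F\cap\{\gamma:M_\gamma\cap\kappa=\gamma\}$ of order type $(2^\theta)^++1$. By the Erdős–Rado theorem there are $i<\sigma$ and $H=\{\gamma_\varepsilon:\varepsilon<\theta\}\subseteq c$, listed increasingly, with $H\cap\gamma\subseteq a_{\gamma,i}$ for all $\gamma\in H$. Since $2^{\lambda_i}<\lambda$, we get $H\cap\gamma\in M_{\gamma+1}$ for $\gamma\in H$.

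Let $\delta_\varepsilon=\sup\{\gamma_\zeta:\zeta<2\varepsilon\}$ and $N_\varepsilon=M_{\delta_\varepsilon}$. The sequence $\langle N_\zeta:\zeta\le\varepsilon\rangle$ is definable from $H\cap\gamma_{2\varepsilon}$ and $\langle M_\beta:\beta\le\gamma_{2\varepsilon}\rangle$. It therefore belongs to $M_{\gamma_{2\varepsilon+1}}=N_{\varepsilon+1}$. For limit $\varepsilon$ we have $\delta_\varepsilon\in c$, which gives (b). $\square_{2.4}$

For the rest of this section fix an admissible iteration. In 2.5, 2.6, 2.9 and 2.10, $\alpha$ is a nonzero ordinal below $\kappa^+$ and at most the length of the iteration. Indexed families of conditions are ordered, padded and united index by index.

**2.5 Claim.** Assume $\theta<\lambda$ is regular, $|T|<\lambda$, and $K_\varepsilon\subseteq{}^T\mathbb P_\alpha$ for $\varepsilon\le\theta$ satisfy:

(a) each $K_\varepsilon$ is closed under padding,

(b) each member of $K_\varepsilon$ has an extension in $K_{\varepsilon+1}$,

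(c) if $\varepsilon$ is a limit, $\bar p^\zeta\in K_\zeta$ increases with $\zeta<\varepsilon$, and the union is a family of conditions, then the union is in $K_\varepsilon$.

Then each $\bar p^0\in K_0$ has an extension in $K_\theta$.

*Proof.* Apply 2.4 to $F=\kappa\setminus S^*_\alpha$, with $y$ listing all these objects and $e_\alpha$. To get $\bar p^{\varepsilon+1}$, take the $<^*$-first extension of $\bar p^\varepsilon$ in $K_{\varepsilon+1}$ and pad it to $N_\varepsilon\cap\kappa$. At limits take unions. The construction up to $\varepsilon+1$ is definable from $y$ and $\langle N_\zeta:\zeta\le\varepsilon\rangle$, so $\bar p^{\varepsilon+1}\in N_{\varepsilon+1}$.

Let $\varepsilon\le\theta$ be a limit and $\delta=N_\varepsilon\cap\kappa$. Every coordinate $\xi$ occurring in the union belongs to $N_\varepsilon$, and its entry has length exactly $\delta$. So $\xi=e_\alpha(\nu)$ for some $\nu<\delta$, and $\delta\notin S^*_\alpha$ gives $\delta\notin S_\xi$. By 2.3(3) the union is a family of conditions, and by (c) it is in $K_\varepsilon$. $\square_{2.5}$

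Let $T$ be a set of functions with a common domain included in $\alpha$. Call $\langle p_s:s\in T\rangle\in{}^T\mathbb P_\alpha$ *coherent* if for all $s,s'\in T$ and $\xi\le\alpha$,
$$s\restriction\xi=s'\restriction\xi\ \Longrightarrow\ p_s\restriction\xi=p_{s'}\restriction\xi.$$

**2.6 Claim.** Assume $|T|<\lambda$ and $\mathcal D$ is a family of fewer than $\lambda$ dense open subsets of $\mathbb P_\alpha$. Then every coherent family on $T$ has a coherent extension all of whose conditions lie in every member of $\mathcal D$.

*Proof.* First consider one $t\in T$ and one $D\in\mathcal D$. Choose $q\in D$ above $p_t$. For $s\in T$ let $\xi(s)\le\alpha$ be the largest $\xi$ with $s\restriction\xi=t\restriction\xi$, and put
$$p'_s=q\restriction\xi(s)\ \cup\ p_s\restriction[\xi(s),\alpha).$$
By coherence and 2.3(1) this is a condition above $p_s$, and $p'_t=q$. If $s\restriction\xi=s'\restriction\xi$, then either $\xi(s),\xi(s')\ge\xi$ or $\xi(s)=\xi(s')<\xi$. In both cases $p'_s\restriction\xi=p'_{s'}\restriction\xi$.

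Now list $T\times\mathcal D$, with repetitions, as $\langle(t_\zeta,D_\zeta):\zeta<\theta\rangle$ for a regular $\theta<\lambda$. Apply 2.5, where $K_\varepsilon$ consists of the coherent families with $p_{t_\zeta}\in D_\zeta$ for all $\zeta<\varepsilon$. Padding and unions preserve coherence. $\square_{2.6}$

**2.7 Conclusion.** All the forcings of an admissible iteration are $\lambda$-distributive and preserve cofinalities.

*Proof.* For $\alpha<\kappa^+$, Claim 2.6 with $|T|=1$ shows that no sequences of length $<\lambda$ are added. As $\lambda$ is singular, no $\lambda$-sequences are added either. The rest follows from 2.3(4). $\square_{2.7}$

**2.8 Definition.** 1) A model $M$ is *suitable* if $M\cap\kappa\in S^\kappa_\sigma$ and $M$ is the union of an increasing $\sigma$-chain of sets that belong to $M$.

2) Let $\bar\beta=\langle\beta_i:i<\sigma\rangle$ be a ladder in $\delta$. A subset of ${}^\delta\lambda$ is *$\bar\beta$-perfect* if for some $i_0<\sigma$ it has the form $\{x_r:r\in\prod_{i_0\le i<\sigma}\lambda_i\}$, where for each $i\ge i_0$ we have $x_r(\beta_i)=r(i)$ and $x_r\restriction\beta_i$ depends only on $r\restriction i$.

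Using a chain $\langle M_\gamma\rangle$ as in 2.4, for every $y$ and every stationary $S\subseteq S^\kappa_\sigma$ we find a suitable $M\ni y$ with $M\cap\kappa\in S$. Since $\lambda^{<\sigma}=\lambda$, suitable models are closed under sequences of length $<\sigma$.

**2.9 Claim.** Assume $M$ is suitable and contains the iteration, $\alpha$, $e_\alpha$ and $p\in\mathbb P_\alpha$. Let $\delta=M\cap\kappa$ and $w=M\cap\alpha$.

Then there are a ladder $\bar\beta$ in $\delta$, ordinals $i(\xi)<\sigma$ for $\xi\in w$, and, for each
$$t\in R:=\prod_{\xi\in w}\ \prod_{i(\xi)\le i<\sigma}\lambda_i,$$
a sequence $x^t=\langle x^t_\xi:\xi\in w\rangle$ of members of ${}^\delta\lambda$, such that:

(A) $x^t$ is the union of an increasing $\sigma$-sequence of conditions in $M\cap\mathbb P_\alpha$ above $p$, which meets every dense open subset of $\mathbb P_\alpha$ belonging to $M$.

(B) $x^t_\xi$ depends only on $t\restriction(\xi+1)$.

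(C) For $\xi\in w$ and $t\in R$, the set $\{x^{t'}_\xi:t'\in R,\ t'\restriction\xi=t\restriction\xi\}$ is $\bar\beta$-perfect, and $x^t_\xi(\beta_i)=t(\xi)(i)$ for $i\ge i(\xi)$.

*Proof.* Write $M=\bigcup_{i<\sigma}A_i$, increasing, with $A_i\in M$ and $|A_i|<\lambda$. Let $i(\xi)$ be the first $i$ with $\xi\in A_i$. For $t\in R$ and $i<\sigma$ let
$$t|i=\langle t(\xi)\restriction i:\xi\in w,\ i(\xi)<i\rangle,\qquad T_i=\{t|i:t\in R\}.$$
Then $T_i\in M$, and $|T_i|<\lambda$ because $\lambda$ is a strong limit.

By induction on $i<\sigma$ we choose, in $M$, coherent families $\bar r^i\le\bar p^i$ on $T_i$ and an ordinal $\beta_i<\delta$. At each stage the sequence of earlier choices belongs to $M$. Start with $r^0_\emptyset=p$.

Given $\bar r^i$, use 2.6 in $M$ to find a coherent $\bar p^i\ge\bar r^i$ whose conditions lie in all dense open sets belonging to $A_i$. Choose $\beta_i<\delta$ above $\sup(A_i\cap\kappa)$, above the earlier $\beta_j$, and above the lengths of all entries in $\bar p^i$.

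Obtain $r^{i+1}_{t|(i+1)}$ from $p^i_{t|i}$ in three moves. Add an empty entry at each missing coordinate $\xi\in w$ with $i(\xi)\le i$. Pad to $\beta_i$. Then append to the entry at $\xi$ the value $t(\xi)(i)$ if $i(\xi)\le i$, and $0$ otherwise. By 2.3(2) these are conditions. The family is coherent, since the value appended at $\xi$ depends only on $t(\xi)$.

For limit $i<\sigma$ let $r^i_{t|i}$ be the union of $\langle p^j_{t|j}:j<i\rangle$. All its entries have length $\sup_{j<i}\beta_j$. This ordinal has cofinality $<\sigma$, so it lies in no $S_\xi$, and 2.3(3) applies.

Finally let $x^t$ be the union of $\langle p^i_{t|i}:i<\sigma\rangle$. Clause (A) holds by construction, and (B) by coherence. For $i\ge i(\xi)$, the sequence $x^t_\xi\restriction\beta_i$ is determined by $p^i_{t|i}\restriction(\xi+1)$, hence by $t\restriction\xi$ and $t(\xi)\restriction i$. The next value of $x^t_\xi$ is $t(\xi)(i)$. This gives (C). $\square_{2.9}$

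In the situation of 2.9, say that $q$ *follows $t$ below $\xi$* if $q(\zeta)\supseteq x^t_\zeta$ for every $\zeta\in w\cap\xi$. By (C), $q$ then determines $t\restriction\xi$. By (A), a condition that follows some $t$ below $\alpha$ extends $p$, and it forces $\delta$ into every club of $\kappa$ that has a $\mathbb P_\alpha$-name in $M$.

**2.10 Claim.** In the situation of 2.9, assume

(a) $\xi_0\le\alpha$, and $q_0\in\mathbb P_{\xi_0}$ follows some member of $R$ below $\xi_0$,

(b) if $\xi\in w\setminus\xi_0$ and $\delta\in S_\xi$, then $q_0$ forces that $\dot B^\xi_\delta$ meets every $\bar\beta$-perfect set of $V$.

Then some $q\ge q_0$ in $\mathbb P_\alpha$ follows a member of $R$ below $\alpha$.

*Proof.* For $\xi_0\le\xi\le\alpha$, let $Y_\xi$ be the set of $q\in\mathbb P_\xi$ above $q_0$ that follow some member of $R$ below $\xi$. We prove by induction on $\eta\le\alpha$ that if $\xi_0\le\xi<\eta$, then each $q\in Y_\xi$ has an extension in $Y_\eta$.

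*Case 1: $\eta=\zeta+1$.* By induction we may assume $q\in Y_\zeta$; say $q$ follows $t$ below $\zeta$. If $\zeta\notin w$ there is nothing to do. If $\zeta\in w$ and $\delta\notin S_\zeta$, let $t'=t$. If $\zeta\in w$ and $\delta\in S_\zeta$, use (b) and (C) to extend $q$ within $\mathbb P_\zeta$ so that it forces $x^{t'}_\zeta\in\dot B^\zeta_\delta$ for a specific $t'$ with $t'\restriction\zeta=t\restriction\zeta$.

By (B), $q$ follows $t'$ below $\zeta$. So $q$ extends the restrictions to $\zeta$ of all the conditions given by (A) for $t'$. Hence $q$ forces the demands of 2.2(1)(b) for every proper initial segment of $x^{t'}_\zeta$, and we have arranged the demand at $\delta$. Thus $q\cup\{(\zeta,x^{t'}_\zeta)\}\in Y_\eta$.

*Case 2: $\eta$ is a limit and $w\cap\eta$ is bounded in $\eta$.* Then $Y_\zeta\subseteq Y_\eta$ for all large $\zeta<\eta$, and the induction hypothesis suffices.

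*Case 3: $\eta$ is a limit and $w\cap\eta$ is unbounded in $\eta$.* Then $\theta=\mathrm{cf}(\eta)<\lambda$. Let $\langle\eta_\varepsilon:\varepsilon\le\theta\rangle$ be increasing and continuous from $\xi$ to $\eta$. Apply 2.5 with $|T|=1$ and $K_\varepsilon=Y_{\eta_\varepsilon}$.

Clause 2.5(a) is clear, and 2.5(b) is the induction hypothesis. For 2.5(c), suppose $q_\zeta$ increases with $\zeta<\varepsilon$ and follows $t_\zeta$ below $\eta_\zeta$. The functions $t_\zeta\restriction\eta_\zeta$ extend one another, since they can be read from the conditions. Choose $t\in R$ extending them all. By (B), the union of the $q_\zeta$ follows $t$ below $\eta_\varepsilon$. $\square_{2.10}$

**2.11 Claim.** Assume

(a) the iteration has length $\kappa^+$ and $S_0=\emptyset$,

(b) $T\subseteq S^\kappa_\sigma$, and $T\setminus S^*_\alpha$ is stationary for every nonzero $\alpha<\kappa^+$.

Then $\mathbb P_{\kappa^+}$ forces $\diamondsuit_T$.

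*Proof.* We show that the sets $D_\delta=\{\nu<\delta:g_0(\delta+\nu)=1\}$ form a diamond sequence on $T$. Let $p$ be a condition, $\dot X$ a name for a subset of $\kappa$, and $\dot E$ a name for a club. By the chain condition, all three may be taken from some $\mathbb P_\alpha$ with $0<\alpha<\kappa^+$.

Choose $M$ as in 2.9 containing them, with $\delta=M\cap\kappa\in T\setminus S^*_\alpha$. Then $\delta\notin S_\xi$ for all $\xi\in w$. So for any $t\in R$, $x^t$ is a condition by 2.3(3). By (A) it extends $p$, forces $\delta\in\dot E$, and decides $\dot X\cap\delta$. Append the characteristic function of the decided set to the entry at $0$. This is allowed since $S_0=\emptyset$, and the resulting condition forces $D_\delta=\dot X\cap\delta$. $\square_{2.11}$

**2.12 Claim.** Assume the iteration has length $\kappa^+$ and $\mathbb P_{\kappa^+}$ forces $\neg\diamondsuit_{S_\xi}$ for every $\xi$. Let $G$ be generic, $\alpha<\kappa^+$ and $G_\alpha=G\cap\mathbb P_\alpha$.

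Then $V[G_\alpha]$ satisfies 2.1, and $V[G]$ is its extension by an admissible iteration of length $\kappa^+$. This iteration has the sets $S_{\alpha+\xi}$ and the names induced by $\dot B^{\alpha+\xi}_\delta$.

*Proof.* Hypothesis 2.1 persists by 2.7. Let $\mathbb P_{\alpha,\eta}$ be defined in $V[G_\alpha]$ as in 2.2, using the coordinates in $[\alpha,\eta)$. We check by induction on $\eta$ that $p\mapsto(p\restriction\alpha,p\restriction[\alpha,\eta))$ is a dense embedding of $\mathbb P_\eta$ into $\mathbb P_\alpha*\dot{\mathbb P}_{\alpha,\eta}$. By 2.7, every member of $\mathbb P_{\alpha,\eta}$ is a function $u\in V$. By the induction hypothesis, $r\in\mathbb P_\alpha$ forces $u\in\dot{\mathbb P}_{\alpha,\eta}$ iff $r\cup u\in\mathbb P_\eta$.

For admissibility, let $\alpha<\eta<\kappa^+$. By 1.2, diamond fails on $S^*_\eta$ in $V[G]$. By 1.4, $\kappa\setminus S^*_\eta$ is fat in $V[G]$. It is then fat in $V[G_\alpha]$, which has the same bounded subsets of $\kappa$. Finally, a diagonal union of $\{S_\xi:\alpha\le\xi<\eta\}$ is included in $S^*_\eta$ modulo a non-stationary set. $\square_{2.12}$

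## §3 Every normal ideal with fat complements is a diamond ideal

For a normal ideal $I\in V$ on $S^\kappa_\sigma$, define in any extension
$$\bar I=\{T\subseteq S^\kappa_\sigma:T\setminus S\text{ is non-stationary for some }S\in I\}.$$

**3.1 Theorem.** Assume

(a) $\lambda$ is a singular strong limit, $\kappa=\lambda^+=2^\lambda$ and $2^\kappa=\kappa^+$,

(b) $I$ is a normal ideal on $S^\kappa_\sigma$.

Then the following are equivalent.

$(\alpha)$ Every member of $I$ has a fat complement in $\kappa$.

$(\beta)$ In some $\lambda$-distributive forcing extension, $\diamondsuit_S$ fails for all $S\in I$.

$(\gamma)$ There is a $\lambda$-distributive $\kappa^+$-c.c. forcing of size $\kappa^+$ in whose extension:

- (i) every stationary subset of $S^\kappa_\sigma$ from $V$ is stationary, so $\bar I\cap V=I$;
- (ii) one ladder system has uniformization on every $T\in\bar I$, so $\Phi_T$ and $\diamondsuit_T$ fail for $T\in\bar I$;
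- (iii) $\diamondsuit_T$ holds for every $T\subseteq S^\kappa_\sigma$ outside $\bar I$.

*Proof.* $(\gamma)\Rightarrow(\beta)$ is immediate.

$(\beta)\Rightarrow(\alpha)$. Suppose $S\in I$ and $\kappa\setminus S$ is not fat. A club and a cardinal witnessing this still do so in any $\lambda$-distributive extension, and $2^\lambda=\lambda^+=\kappa$ holds there. By 1.4, $\diamondsuit_S$ holds there too.

$(\alpha)\Rightarrow(\gamma)$. We define an iteration of length $\kappa^+$ with every $S_\xi\in I$. Any such iteration is admissible, because $S^*_\alpha\in I$ by normality.

Let $S_0=\emptyset$. For $\delta\in S^\kappa_\sigma$, let $L_\delta$ enumerate $\{\nu<\delta:g_0(\delta+\nu)=1\}$ if this set is cofinal in $\delta$ of order type $\sigma$. Otherwise let $L_\delta$ be a ladder fixed in $V$.

At a step $\xi>0$ we are given $S_\xi\in I$ and $\mathbb P_\xi$-names $\dot c^\xi_\delta$, for $\delta\in S_\xi$, for members of $\prod_i\lambda_i$. Let $\dot B^\xi_\delta$ name
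$$\{x\in{}^\delta\lambda:x(L_\delta(i))=c^\xi_\delta(i)\text{ for all large }i<\sigma\}.$$

By 2.7, a sequence $\langle c_\delta:\delta\in S\rangle$ of the final model is a subset of a set in $V$ of size $\kappa$. It therefore has a nice $\mathbb P_\alpha$-name for some $\alpha<\kappa^+$. There are $\kappa^+$ such names, and $|I|\le\kappa^+$. So the usual bookkeeping arranges that every such sequence, on every $S\in I$, is treated at some step. We also arrange that $S_\xi=\emptyset$ for unboundedly many $\xi$. Let $G$ be generic for $\mathbb P_{\kappa^+}$.

The size, chain condition and distributivity are given by 2.3(4) and 2.7. Clause (ii) follows from 2.3(5), since uniformization passes to subsets and ignores non-stationary sets.

For (i), let $T\subseteq S^\kappa_\sigma$ be stationary in $V$, let $p$ be a condition, and let $\dot E$ name a club. Take $0<\alpha<\kappa^+$ such that $p$ and $\dot E$ come from $\mathbb P_\alpha$. Apply 2.9 to a model $M\ni\dot E$ with $\delta=M\cap\kappa\in T$, and pick any $t\in R$.

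Let $q_0\in\mathbb P_1$ have as its entry $x^t_0$ followed by the characteristic function, on $\delta$, of $\{\beta_i:i<\sigma\}$. Then $q_0$ forces $L_\delta=\bar\beta$. A $\bar\beta$-perfect set realizes a tail of every member of $\prod_i\lambda_i$ along $\bar\beta$, and this product gains no new members. So 2.10(b) holds with $\xi_0=1$. Claim 2.10 now gives a condition above $p$ forcing $\delta\in\dot E$.

For (iii), let $T\subseteq S^\kappa_\sigma$ be in $V[G]$ and outside $\bar I$. Choose $\alpha<\kappa^+$ with $T\in V[G_\alpha]$ and $S_\alpha=\emptyset$. Every $S^*_\eta$ belongs to $I$, so $T\setminus S^*_\eta$ is stationary in $V[G]$, hence in $V[G_\alpha]$. By (ii) and 2.12, the rest of the iteration is admissible in $V[G_\alpha]$, and its first set is empty. Claim 2.11, applied there, gives $\diamondsuit_T$ in $V[G]$. $\square_{3.1}$

**3.2 Conclusion.** Assume 3.1(a), and let $S\subseteq S^\kappa_\sigma$ be stationary. Then the following are equivalent.

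(a) $\kappa\setminus S$ is fat.

(b) Some $\lambda$-distributive forcing makes $S$ non-stationary.

(c) Some $\lambda$-distributive forcing preserves cofinalities, keeps $S$ stationary, and adds a ladder system with uniformization on $S$.

(d) Some $\lambda$-distributive forcing makes $\diamondsuit_S$ fail.

*Proof.* Apply 3.1 to the ideal of subsets of $S^\kappa_\sigma$ that are included in $S$ modulo a non-stationary set. This shows that (a), (c) and (d) are equivalent. Clearly (b) implies (d). The implication from (a) to (b) is the club shooting of [AS]. It also follows from 2.7 and 2.3(5), for the one-step iteration with $S_0=S$ and all $B^0_\delta$ empty. $\square_{3.2}$

**3.3 Remark.** 1) A non-reflecting subset of $S^\kappa_\sigma$ has a fat complement, so 3.2 includes the sets treated in [Sh:186] and [Sh:667].

2) Clause (ii) of 3.1 cannot be demanded of all ladder systems on a stationary set, by [Sh:667, 1.1].

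3) Clause (i) cannot in general be extended to other cofinalities. Under $\square^*_\lambda$, diamond holds on every set that reflects stationarily often [Sh:186]. So in that case the reflection points of each $S\in I$ must become non-stationary.

4) The implication $(\beta)\Rightarrow(\alpha)$ does not need $\lambda$ to be a strong limit. We have not settled whether the converse does.

## §4 Weak diamond can fail densely while all stationary sets reflect

By 1.4 the diamond ideal is proper. We now show that it can nevertheless be dense among the stationary subsets of $S^\kappa_\sigma$. The idea of adding the stationary sets generically, so that the whole forcing becomes directed closed, is taken from [GR], where it is used for one set.

**4.1 Theorem.** Assume 3.1(a). Then there is a $\kappa$-directed closed, $\kappa^+$-c.c. forcing of size $\kappa^+$ in whose extension:

$(\alpha)$ every stationary $T\subseteq S^\kappa_\sigma$ has a stationary subset $T'$ such that $\Phi_{T'}$ fails;

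$(\beta)$ every subset of $\kappa$ lies in an intermediate extension by a $\kappa$-directed closed forcing of size $\kappa$.

*Proof.* Call the ground model $V_0$.

*Step A: colourings.* Fix $\delta\in S^\kappa_\sigma$. There are $\kappa$ ladders $\bar\beta$ in $\delta$. A $\bar\beta$-perfect set is determined by the at most $\lambda$ sequences $x_r\restriction\beta_i$, so there are $\kappa$ such sets in all. Each has size $\prod_i\lambda_i=\kappa$. Bernstein's construction gives $F_\delta:{}^\delta\lambda\to2$ taking both values on every one of them. A $\lambda$-distributive extension has no new perfect sets, so $F_\delta$ keeps this property there.

*Step B: the stationary sets.* For $\eta\le\kappa^+$, let $\mathbb A_\eta$ consist of the functions from subsets of $\eta$ of size $\le\lambda$ into ${}^{<\kappa}2$, ordered by extension of entries. Let $H$ be generic for $\mathbb A_{\kappa^+}$, with generic functions $f_\zeta:\kappa\to2$. Put $V=V_0[H]$ and
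$$S^\zeta=\{\delta\in S^\kappa_\sigma:f_\zeta(\delta)=1\}.$$

We check that if $e:\kappa\to\kappa^+$ is in $V_0$, then $\nabla_\nu S^{e(\nu)}$ has a fat complement in $V$. Fix a condition $a_0$, a name $\dot E$ for a club, and a regular uncountable $\theta<\lambda$. Build increasing conditions $a_\varepsilon$ and an increasing continuous sequence of ordinals $\gamma_\varepsilon$, for $\varepsilon\le\theta$. Let $a_{\varepsilon+1}$ force a point of $(\gamma_\varepsilon,\gamma_{\varepsilon+1})$ into $\dot E$, with all its entries shorter than $\gamma_{\varepsilon+1}$. At a limit $\varepsilon$, extend the union of the earlier conditions to force $f_{e(\nu)}(\gamma_\varepsilon)=0$ for all $\nu<\gamma_\varepsilon$. Then $a_\theta$ forces that $\{\gamma_\varepsilon:\varepsilon\le\theta\text{ a limit}\}$ is the required closed set.

*Step C: the iteration.* In $V_0$ fix $z:\kappa^+\to\kappa^+$ with $z(\xi)\le\xi$, taking each value unboundedly often. In $V$ define an iteration of length $\kappa^+$ by
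$$S_\xi=S^{z(\xi)},\qquad B^\xi_\delta=\{x\in{}^\delta\lambda:F_\delta(x)\ne h^\xi(\delta)\},$$
where $\dot h^\xi$ is a $\mathbb P_\xi$-name for a function from $\kappa$ to $2$. By Step B it is admissible. Arrange by bookkeeping that for each $\zeta$, every $h:\kappa\to2$ of the final model $V[G]$ occurs at a step $\xi$ with $z(\xi)=\zeta$. By 2.3(5), $\Phi_{S^\zeta}$ fails in $V[G]$ for every $\zeta$.

Hence 2.12 applies to every $\alpha<\kappa^+$. In $V[G_\alpha]$ we can use 2.10 for the rest of the iteration, with $\xi_0=0$ and $q_0$ empty, since Step A gives 2.10(b) for every ladder. As in the proof of 3.1(i), we conclude:

$(**)$ every stationary subset of $S^\kappa_\sigma$ in $V[G_\alpha]$ is stationary in $V[G]$.

*Step D: closure.* Let $0<\alpha\le\eta\le\kappa^+$. Let $\dot{\mathbb P}_\alpha$ be an $\mathbb A_\eta$-name for the last forcing of an iteration of length $\alpha$ with sets $S^{z(\xi)}$. Let $\mathbb R$ consist of the pairs $(a,p)\in V_0$ such that:

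- $a\in\mathbb A_\eta$ is nonempty and $a\Vdash p\in\dot{\mathbb P}_\alpha$;
- $z(\xi)\in\mathrm{dom}(a)$ for all $\xi\in\mathrm{dom}(p)$;
- for some $\beta$, called the height, all entries of $p$ have length $\beta$ and all entries of $a$ have length $\beta+1$.

The set $\mathbb R$ is dense in $\mathbb A_\eta*\dot{\mathbb P}_\alpha$: decide $p$, pad it, and then extend $a$. It has size $\kappa$ when $\eta<\kappa^+$.

Let $D\subseteq\mathbb R$ be directed of size $\le\lambda$. Let $(a,p)$ be its union and $\beta$ the supremum of its heights. If $\beta$ is attained, then by directedness every entry of $(a,p)$ occurs in a member of $D$ of height $\beta$. If $\beta$ is not attained, all entries have length $\beta$. In that case append $0$ to each entry of $a$; this forces $\beta\notin S_\xi$ for all $\xi\in\mathrm{dom}(p)$. In both cases 2.3(3) shows that we have an upper bound in $\mathbb R$.

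So $\mathbb R$ is $\kappa$-directed closed. With $\alpha=\eta=\kappa^+$ and the iteration of Step C, it is the forcing of the theorem. Its size is $\kappa^+$, and it is $\kappa^+$-c.c. because both factors are.

*Step E: conclusion.* Let $T\subseteq\kappa$ be in $V[G]$. Choose $0<\alpha<\kappa^+$ with $T\in V[G_\alpha]$. The iteration up to $\alpha$ and a name for $T$ are coded by a subset of $\kappa$. So they lie in $V_0[H\cap\mathbb A_\eta]$ for some $\eta\in[\alpha,\kappa^+)$. Thus
$$T\in V_1:=V_0[H\cap\mathbb A_\eta][G_\alpha],$$
and Step D gives $(\beta)$.

Suppose also that $T\subseteq S^\kappa_\sigma$ is stationary. By the product lemma, $\langle f_\zeta:\zeta\ge\eta\rangle$ is generic over $V_1$, and the resulting extension is $V[G_\alpha]$. The forcing that adds it is still $\kappa$-closed in $V_1$.

We claim that $T\cap S^\eta$ is stationary in $V[G_\alpha]$. Work in $V_1$, with a given condition $a_0$ and a name $\dot E$ for a club. Build a continuous increasing chain $\langle a_\varepsilon:\varepsilon<\kappa\rangle$ in which $a_{\varepsilon+1}$ forces some $\gamma_\varepsilon>\varepsilon$ into $\dot E$. Choose $\delta\in T$ such that for all $\varepsilon<\delta$, both $\gamma_\varepsilon$ and the lengths of the entries of $a_\varepsilon$ are below $\delta$. Then $a_\delta$ forces $\delta\in\dot E$, and it can be extended to force $\delta\in S^\eta$.

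By $(**)$, the set $T'=T\cap S^\eta$ is stationary in $V[G]$. Since $\Phi_{S^\eta}$ fails there, so does $\Phi_{T'}$. $\square_{4.1}$

**4.2 Conclusion.** Assume that the existence of infinitely many supercompact cardinals is consistent. Then the following are consistent together:

(a) GCH,

(b) every stationary subset of $\aleph_{\omega+1}$ reflects,

(c) every stationary subset of $S^{\aleph_{\omega+1}}_\omega$ has a stationary subset on which weak diamond fails.

*Proof.* Start with Magidor's model [Ma], built over a model of GCH. It satisfies (a) and (b). Moreover, (b) holds in each of its extensions by an $\aleph_{\omega+1}$-directed closed forcing of size $\aleph_{\omega+1}$; see [HL, Theorem 3.23].

Apply 4.1 with $\lambda=\aleph_\omega$. This preserves GCH and gives (c). A stationary set of the extension is stationary in an intermediate model as in 4.1$(\beta)$, so it reflects there. No bounded subsets of $\aleph_{\omega+1}$ are added, so it still reflects in the full extension. $\square_{4.2}$

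**4.3 Remark.** By [R1], $\mathrm{SAP}_\lambda$ and $2^\lambda=\lambda^+$ imply diamond on every set that reflects stationarily often. So $\mathrm{SAP}_{\aleph_\omega}$ fails in the model of 4.2, which answers Question 2 of [R2]. For that consequence alone, the forcing of [GR] could replace 4.1.
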